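# Marginal stability and critical behavior at the reconstruction threshold on trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** A color is broadcast from the root of a tree through noisy channels. Mézard and Montanari showed that it can be reconstructed from a distant generation exactly when a replica symmetry breaking equation has a non-trivial solution. We determine how this solution appears. For every channel with positive entries, the threshold is the first point at which the Kesten–Stigum parameter, computed inside the pure states, equals one. At a discontinuous threshold we prove mean-field bounds on the critical exponents, and we show that they are attained by Potts channels with many colors and large degree. For frustrated channels, we replace the variational bound of Mézard and Montanari by a variational principle that gives the exact threshold.

## I. INTRODUCTION

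A color $X_0$, uniform in $\{1,\dots,q\}$, is placed at the root of the infinite $k$-ary tree, $k\ge2$. A vertex of color $x$ gives each of its children, independently, the color $y$ with probability $\pi(y|x)$. Let $I_\ell$ be the mutual information between $X_0$ and generation $\ell$. Reconstruction is *solvable* if $I_\infty=\lim I_\ell>0$. Throughout, all entries of $\pi$ are positive.

We tune the noise through the family
$$\pi_t(y|x)=t\,\pi(y|x)+(1-t)/q,\qquad 0<t<t_{\max},$$
where $t_{\max}$ is the point at which positivity is lost. The problem is unsolvable below a threshold $t_{\rm r}$ and solvable above it. Whenever we discuss this threshold we assume $t_{\rm r}<t_{\max}$. The main examples are the Potts channels $\pi(y|x)=\lambda\delta_{xy}+(1-\lambda)/q$. The ferromagnetic ($\lambda>0$) and antiferromagnetic ($\lambda<0$) ones form two such families, with $t=|\lambda|$.

Kesten and Stigum (KS) [1] proved solvability when $k|\lambda_2|^2>1$, where $\lambda_2$ is the eigenvalue of second largest modulus. Let $t_{\rm KS}$ be the point of equality. For Potts channels $t_{\rm r}=t_{\rm KS}$ when $q=2$ [2]. By recent preprints [3], the same holds for $q=3$ and for the ferromagnet with $q=4$; large degrees were treated earlier in [4, 5]. In contrast, Sly [4, Theorem 1.2] proved that $t_{\rm r}<t_{\rm KS}$ for all $q\ge5$ and all $k$.

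Mézard and Montanari [6] obtained two general results. First, solvability is equivalent to the existence of a non-trivial solution of the one-step replica symmetry breaking (1RSB) equation with Parisi parameter one. The threshold is thus a dynamical glass transition. Second, for frustrated kernels, a negative value of a complexity functional $\Sigma$ implies solvability. They expected this bound not to be tight when $t_{\rm r}<t_{\rm KS}$. On random graphs, the global optimum of the analogous functional is now known to locate the condensation transition [7].

Spin glass theory predicts more than the existence of a solution. At a dynamical transition the pure states should be marginally stable [8]. The order parameter should have a square-root singularity, and the point-to-set length should diverge with exponent $1/2$. Montanari and Semerjian [9] derived the last two properties for the diluted $p$-spin model at zero temperature, where the recursion is scalar, and gave numerical evidence at positive temperature. The rigorous stability results we know for broadcast channels concern the trivial solution [10], the binary symmetric channel [11], or Potts channels above $t_{\rm KS}$ [12]. They do not cover the non-trivial solution at a threshold below $t_{\rm KS}$.

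Let $\mathcal T$ be the tail $\sigma$-field of the process, so that conditioning on $\mathcal T$ selects a pure state. Define
$$\chi_n=\sum_{|i|=n}I(X_0;X_i\,|\,\mathcal T),\qquad \rho=\lim_{n\to\infty}\chi_n^{1/n},$$
where the sum is over generation $n$. Thus $\rho$ is the growth rate of the spin glass susceptibility within a state. It equals $k|\lambda_2|^2$ in the unsolvable phase. We prove that, for every positive kernel, $\rho\le1$ and
$$t_{\rm r}=\min\{t:\rho(\pi_t)=1\}.\tag{1}$$
In this conditional form the KS criterion is always tight.

Suppose next that $t_{\rm r}<t_{\rm KS}$. Then $I_*=I_\infty(t_{\rm r})$ is positive. For $0<\theta<I_*$ define the length
$$\ell_\theta(\delta)=\min\{\ell: I_\ell(t_{\rm r}-\delta)\le I_*-\theta\}.$$
We prove that, for small $\delta>0$,
$$I_\infty(t_{\rm r}+\delta)-I_*\ge c\sqrt\delta,\qquad I_\ell(t_{\rm r})-I_*\ge \frac c\ell,\qquad \ell_\theta(\delta)\ge \frac c{\sqrt\delta}.\tag{2}$$
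The first bound holds for every positive kernel. The other two hold for *definite* kernels: symmetric ones whose eigenvalues on mean-zero vectors are all positive or all negative. The negative case is the frustrated class of [6]. In particular, (2) holds for Potts channels with any $q\ge5$ and any $k$. For large $q$ and $k$ we also prove the three matching upper bounds.

Finally, for frustrated kernels we show that $t_{\rm r}$ is exactly the point at which $\Sigma$ acquires a non-trivial *local* minimum.

Section II expresses differences between solutions of the recursion through products of random matrices. Section III proves (1), and Section IV proves (2). Section V contains the variational principle and Section VI the exact Potts exponents. Section VII lists open problems. Two appendices contain the technical estimates.

## II. DISTRIBUTIONAL RECURSION

### A. Definitions

For $w\in\mathbb R^q$, let $\bar w$ be the mean of its entries and $(\pi w)(x)=\sum_y\pi(y|x)w(y)$. Products of vectors are componentwise, and $\mathbf 1$ is the all-ones vector. Positive constants $c,C$ may change from line to line. They never depend on the depth or on $\delta$.

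We encode a posterior distribution $\eta$ of the root by $w=q\eta$, a point of $\Delta=\{w\ge0:\bar w=1\}$. Let $\mathcal P$ be the compact convex set of laws on $\Delta$ with barycenter $\mathbf 1$. Functions on $\Delta$ are extended homogeneously, $g(w)=\bar w\,g(w/\bar w)$. This preserves convexity and turns affine functions into linear ones. Write $Q[g]=\int g\,dQ$ and set
$$T(Q_1,\dots,Q_k)[g]=\mathbb E\,g\Big(\prod_{i=1}^k\pi w_i\Big),\qquad TQ=T(Q,\dots,Q),$$
with independent $w_i\sim Q_i$. Let $P$ be the uniform law on the corners of $\Delta$. By Bayes' rule, the posterior given generation $\ell$ has law $Q_\ell=T^\ell P$. The equation $TQ=Q$ is the 1RSB equation of [6], and $\delta_{\mathbf 1}$ is its trivial solution.

We use the degradation order, a standard tool in coding theory [13]: $Q\preceq Q'$ if $Q[g]\le Q'[g]$ for all continuous convex $g$. Every $Q\in\mathcal P$ satisfies $\delta_{\mathbf 1}\preceq Q\preceq P$, and $T$ is monotone in each argument. Hence $Q_\ell$ decreases to a fixed point $Q_*$ that dominates all other fixed points. Solvability means $Q_*\ne\delta_{\mathbf 1}$.

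Let $T_t$ be the map associated with $\pi_t$. For $t<t'$,
$$\pi_tw=\pi_{t'}\big(\mathbf 1+\tfrac t{t'}(w-\mathbf 1)\big).$$
So $T_tQ\preceq T_{t'}Q$, and $Q_*(t)$ increases with $t$.

Put $\|g\|_r=\max_{2\le j\le r}\sup_\Delta|D^jg|$. For a difference $u$ of two elements of $\mathcal P$, let
$$\|u\|=\sup\{u[g]:\|g\|_2\le1\}.$$
This is Zolotarev's distance, and it metrizes weak convergence on $\mathcal P$. Let $h(w)=|w-\mathbf 1|^2/2$ on $\Delta$. If $\|g\|_2\le1$, then $h\pm g$ are convex. Therefore $\|u\|=u[h]$ whenever $u\succeq0$.

Every law in the range of $T$ is supported on $\{w\ge p\mathbf 1\}$, where $p=(\min\pi)^k$. This has two consequences.

First, by modifying $x\log x$ on $[0,p]$, we can write $I_\ell=Q_\ell[e]$ for $\ell\ge1$, with $e$ smooth and uniformly convex on $\Delta$. Then
$$c\|u\|\le u[e]\le C\|u\|\qquad\text{for }u\succeq0.\tag{3}$$

Second, writing $w=p\mathbf 1+(1-p)w'$ with $w'\in\Delta$ shows that $Q_*\preceq p\delta_{\mathbf 1}+(1-p)P$. Hence
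$$v:=P-Q_*\succeq p\,(P-\delta_{\mathbf 1}).\tag{4}$$

### B. Products of random matrices

A *step of type* $(Q,Q')$ is the random matrix
$$A=\mathrm{diag}(M)\,\pi,\qquad M=\prod_{i=2}^k\pi w_i.$$
Here $j$ is uniform in $\{0,\dots,k-1\}$. Given $j$, the $w_i$ are independent, $j$ of them with law $Q$ and the others with law $Q'$. Replacing the arguments of $T$ one at a time gives, for $u=Q-Q'$,
$$(TQ-TQ')[g]=k\,\mathbb E\,u[g\circ A]=:(Lu)[g].\tag{5}$$
After $n$ generations, the difference of two trajectories is therefore $k^n\mathbb E\,u[g\circ A_n\cdots A_1]$, with independent steps.

The entries of a step lie between two positive constants. So in any product $B$ of steps, all entries are within a fixed factor of each other. If $|B|$ is their sum, then $|BB'|\asymp|B||B'|$. Define
$$\kappa(B)=\|\wedge^2B\|^2/|B|^3,$$
where $\|\wedge^2B\|^2$ is the sum of the squared $2\times2$ minors. Then $\kappa(BB')\le C\kappa(B)\kappa(B')$.

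For independent steps of type $(Q_*,Q_*)$, set
$$a_n=k^n\,\mathbb E\,\kappa(A_n\cdots A_1),\qquad \mathcal Lg=k\,\mathbb E\,g\circ A_1.$$
Since $a_{n+m}\le Ca_na_m$, the limit $\rho=\lim a_n^{1/n}$ exists, and
$$a_n\ge c\rho^n.\tag{6}$$
Proposition 1 identifies this $\rho$ with the one in the Introduction. The next two lemmas are proved in Appendix A.

**Lemma 1.** *Let $B$ be a product of steps.*

*(i) For each $r\ge2$, $\|g\circ B\|_r\le C_r\,\kappa(B)\|g\|_r$.*

*(ii) If the support of $Q\in\mathcal P$ spans $\mathbb R^q$, then $(Q-\delta_{\mathbf 1})[h\circ B]\ge c_Q\,\kappa(B)$.*

In particular, a product of $n$ operators of the form (5) has norm at most $Ck^n\mathbb E\kappa(A_n\cdots A_1)$.

**Lemma 2.** *For each $\gamma>0$ there are a neighborhood of $\pi$ and a ball $\mathcal U$ around $Q_*$ with the following property. Any independent steps with kernels in that neighborhood and types in $\mathcal U\times\mathcal U$ satisfy*
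$$c\,(\rho-\gamma)_+^n\le k^n\,\mathbb E\,\kappa(A_n\cdots A_1)\le C(\rho+\gamma)^n.$$

We also need a restricted version. Let $V\ni\mathbf 1$ be the linear span of the support of $Q_*$. The fixed point equation and multilinearity give $\prod_{i=1}^k\pi w_i\in V$ for all $w_i\in V$. Thus every $T_t$ preserves the laws supported in $V$, and the corresponding steps map $V$ into itself. Both lemmas hold, with the same proofs, for these laws and the kernels $\pi_t$, once $\Delta$ and $\wedge^2B$ are restricted to $V$. We denote the resulting quantities by $a_n^V$ and $\rho_V\le\rho$.

## III. MARGINAL STABILITY

**Proposition 1.** *Let $\pi$ be any positive kernel.*

*(a) We have*
$$\lim_n\chi_n^{1/n}=\lim_n(I_n-I_\infty)^{1/n}=\rho\le1.$$
*If $\pi$ is unsolvable, then $\rho=k|\lambda_2|^2$.*

*(b) If $\rho(\pi)<1$ and $\pi'$ is close to $\pi$, then $\|Q_*(\pi')-Q_*(\pi)\|\le C|\pi'-\pi|$, and $\pi'$ is solvable if and only if $\pi$ is.*

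*Consequently $\rho=1$ on the boundary of the set of solvable positive kernels, and (1) holds.*

**Proof.** (a) Fix $i$ in generation $n\ge1$. By backward martingale convergence, $I(X_0;X_i|\mathcal T)$ is the limit, as $\ell\to\infty$, of the conditional information given generation $\ell$. Revealing $X_i$ replaces the law at $i$ by $P$, while the laws on the side branches converge to $Q_*$. The chain rule gives
$$\chi_n=k^n\,\mathbb E\,v[e\circ A_n\cdots A_1].$$
Lemma 1, (4) and the uniform convexity of $e$ imply $\chi_n\asymp a_n$.

By (3), $I_n-I_\infty\asymp\|Q_n-Q_*\|$. Choose $n_0$ such that $Q_n\in\mathcal U$ for $n\ge n_0$. Then (5) and Lemma 2 give $\|Q_n-Q_*\|\le C(\rho+\gamma)^n$.

For the lower bound, start from $R=Q_*+sv$ with $0<s<1$. We have $Q_*\preceq T^jR\preceq Q_j$, so $T^jR\in\mathcal U$ for $j\ge n_0$. For small $s$ this also holds for $j<n_0$, by continuity. Using (4) and both lemmas,
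$$\|Q_n-Q_*\|\ge(T^nR-Q_*)[h]=s\,k^n\,\mathbb E\,v[h\circ A_n\cdots A_1]\ge cs\,(\rho-\gamma)_+^n.$$
This identifies the rate. The left side is bounded, so $\rho\le1$.

If $Q_*=\delta_{\mathbf 1}$, every step equals $\pi$. The spectral radius of $\wedge^2\pi$ is $|\lambda_2|$, so $\rho=k|\lambda_2|^2$.

(b) Take $\gamma$ with $\rho+\gamma<1$. Let $T'$ be the map for $\pi'$, and let $R_{n+1}=T'R_n$ and $u_n=R_n-Q_*$. Then
$$u_{n+1}=L_nu_n+(T'R_n-TR_n),$$
where $L_n$ has type $(R_n,Q_*)$. The last term has norm at most $C|\pi'-\pi|$. As long as the trajectory has stayed in $\mathcal U$, Lemma 2 yields
$$\|u_n\|\le C(\rho+\gamma)^n\|u_0\|+C|\pi'-\pi|.\tag{7}$$
If $\|u_0\|$ and $|\pi'-\pi|$ are small, induction shows that (7) holds for all $n$. Taking $R_0=T'^{\,N}P$ with $N$ large and fixed gives the Lipschitz bound. Solvability of $\pi$ therefore passes to $\pi'$.

If $\pi$ is unsolvable, then $Q_*(\pi')$ and $\delta_{\mathbf 1}$ are two fixed points of $T'$ in $\mathcal U$. By (5) and Lemma 2, their distance is at most $C(\rho+\gamma)^n$ for every $n$. They coincide.

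Finally, (b) applied to the uniform kernel gives $t_{\rm r}>0$, and then $\rho(t_{\rm r})=1$. Below $t_{\rm r}$, the quantity $\rho(t)=kt^2|\lambda_2(\pi)|^2$ is at most one, and it is either zero or strictly increasing. So it is less than one, which proves (1). ∎

The KS bound is the special case of $\rho\le1$ in which the tail is trivial.

## IV. CRITICAL BEHAVIOR

### A. Expansion at a marginal point

Fix $t$, and let $T,Q_*,V,\mathcal L$ refer to $\pi_t$. Write $u=Q-Q_*$ and expand $T(Q_*+u)$ by multilinearity. Each copy of $u$ can be bounded either by $\|u\|$, at the cost of two derivatives of the test function, or by its total variation. This gives
$$(T_{t+\delta}Q-Q_*)[g]=u[\mathcal Lg]+O\big(\|g\|_4(\|u\|^2+|\delta|)\big).\tag{8}$$

**Lemma 3.** *If $\rho=1$, there is a smooth, convex, non-linear $f$ on $\Delta$ such that $\mathcal Lf-f$ is linear. If $\rho_V=1$, there is such an $f$ on $\Delta\cap V$, and a constant $b>0$, such that for $Q$ supported in $V$,*
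$$(T_{t+\delta}Q-Q_*)[f]=u[f]+\delta\,(b+o(1))+\binom k2T(u,u,Q_*,\dots,Q_*)[f]+O(\|u\|^3)\tag{9}$$
*as $\delta,\|u\|\to0$. The quadratic term is $O(\|u\|^2)$.*

**Proof.** For $z<1$, consider the convex function
$$f_z=\sum_{n\ge1}z^n\mathcal L^nh\Big/\sum_{n\ge1}z^na_n .$$
By (6), the denominator diverges as $z\uparrow1$. Lemma 1 gives $\|f_z\|_r\le C_r$ and $(P-\delta_{\mathbf 1})[f_z]\ge c$. Also $\|z\mathcal Lf_z-f_z\|_2\to0$. By Arzelà–Ascoli, a subsequence converges modulo linear functions to the required $f$.

The same construction works on $V$, with $a_n^V$ in the denominator. There Lemma 1(ii) applies to $Q_*$, so $(Q_*-\delta_{\mathbf 1})[f]>0$.

For $\delta=0$, (9) is the multilinear expansion carried one order further. The derivative $\partial_tT_tQ[f]$ is continuous in $(t,Q)$. Since $\partial_t\pi_tw=\pi_t(w-\mathbf 1)/t$, its value at $Q_*$ is
$$b=\tfrac1t\,Q_*[D\mathcal Lf(w)\cdot(w-\mathbf 1)]=\tfrac1t\,Q_*[Df(w)\cdot(w-\mathbf 1)]\ge\tfrac1t\,(Q_*-\delta_{\mathbf 1})[f]>0,$$
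where the first inequality is convexity. ∎

### B. Marginal points are phase transitions

**Proposition 2.** *Let $\pi$ be any positive kernel, and suppose $\rho(t)=1$. Then at least one of the following holds.*

*(i) $I_\infty(t+\delta)-I_\infty(t)\ge c\sqrt\delta$ for all small $\delta>0$.*

*(ii) $V(t')$ strictly contains $V(t)$ for all $t'>t$.*

*In particular, $\rho(t)<1$ for almost every $t$. If $t_{\rm r}<t_{\rm KS}$, the problem is solvable at $t_{\rm r}$, we have $\rho_V(t_{\rm r})=1$, and (i) holds at $t_{\rm r}$.*

**Proof.** Suppose first that $\rho_V=1$. The sequence $T_{t+\delta}^nQ_*$ increases to a fixed point $Q\preceq Q_*(t+\delta)$ supported in $V$. For this $Q$, the left side of (9) equals $u[f]$. Hence either $\|u\|$ exceeds a fixed constant, or $b\delta/2\le C\|u\|^2$. With (3), this proves (i).

Suppose now that $\rho_V<1$. Take the function $f$ constructed on all of $\Delta$. Since $\sum a_n^V<\infty$, it is linear on $V$. After subtracting its tangent at $\mathbf 1$, we have $f\ge0$, $f\not\equiv0$, and $f=0$ on $\Delta\cap V$. Both $f$ and $\mathcal Lf$ vanish to first order at $\mathbf 1$, so $\mathcal Lf=f$ exactly.

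Let $t'>t$, and use primes for the objects at $t'$. Monotonicity in each factor of $M$ gives the first inequality in
$$\mathcal L'f(w)\ge k\,\mathbb E f(M\pi_{t'}w)\ge\frac{t'}t\,k\,\mathbb Ef(M\pi_tw)=\frac{t'}tf(w).$$
The second follows from convexity, because $\pi_tw=\frac t{t'}\pi_{t'}w+(1-\frac t{t'})\mathbf 1$ and $f(M)=0$. Thus $\mathcal L'^{\,n}f\ge(t'/t)^nf$.

Assume $V(t')=V$. Then $\mathcal L'^{\,n}f$ is non-negative and vanishes at $\mathbf 1$. Taylor's formula and Lemma 1 bound it by $Ca_n(t')$. This forces $\rho(t')\ge t'/t>1$, contradicting Proposition 1. Since $V(\cdot)$ increases together with $Q_*(\cdot)$, (ii) follows.

Alternative (ii) occurs at most $q-1$ times. Alternative (i) occurs only where the monotone function $I_\infty$ is not differentiable. So $\{t:\rho(t)=1\}$ has measure zero.

Finally, let $t_{\rm r}<t_{\rm KS}$. At $t_{\rm r}$ we have $\rho=1>k|\lambda_2|^2$, so $Q_*$ is non-trivial. If $\rho_V<1$, then (7), restricted to $V$, keeps $T_t^nQ_*$ close to $Q_*$ for all $n$ and all $t$ slightly below $t_{\rm r}$. Since $Q_n(t)\succeq T_t^nQ_*$, these $t$ would be solvable. Hence $\rho_V=1$. ∎

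### C. Definite kernels

**Lemma 4.** *If $\pi$ is definite, then $a_n\le C\rho^n$.*

**Proof.** Let $B,B'$ be independent products of $n$ steps of type $(Q_*,Q_*)$. Since $\pi$ is symmetric, $B'^{\top}\pi B$ is $\pi$ times a product of $2n$ independent steps. Put
$$J=\wedge^2\pi,\qquad Y=k^n\,\mathbb E\big[(\wedge^2B)(\wedge^2B)^\top/|B|^3\big],$$
so that $\operatorname{tr}Y=a_n$. Then
$$a_{2n}\ge c\,k^{2n}\,\mathbb E\,\kappa(B'^{\top}\pi B)\ge c\operatorname{tr}(JYJY)\ge c\,(\operatorname{tr}JY)^2.$$
The last step is Cauchy–Schwarz for the symmetric matrix $Y^{1/2}JY^{1/2}$.

We claim that $|\operatorname{tr}JY|\ge c\,a_n$. If $\pi$ is positive definite, so is $J$, and the claim is immediate. In the frustrated case, let $y,y'$ be two columns of $B$. Choose $\xi$ of mean zero with $y\wedge y'=y\wedge\xi$. Then
$$\langle y\wedge y',J\,(y\wedge y')\rangle=(y\cdot\pi y)(\xi\cdot\pi\xi)-(y\cdot\pi\xi)^2\le-c|y|^2|\xi|^2\le-c|y\wedge y'|^2.$$
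Here we used that $y$ and $\pi$ have positive entries. Summing over pairs of columns proves the claim.

Thus $a_{2n}\ge ca_n^2$. Iteration gives $ca_{2^jn}\ge(ca_n)^{2^j}$, and therefore $ca_n\le\rho^n$. ∎

**Proposition 3.** *Let $\pi$ be definite and $\rho(t)=1$. Then $I_\ell(t)-I_\infty(t)\ge c/\ell$ for $\ell\ge1$. Moreover, for small $\delta>0$,*
$$I_\ell(t-\delta)\ge I_\infty(t)-C\ell\delta\qquad\text{for }\ell\le c/\sqrt\delta.$$
*In particular, all of (2) holds when $t_{\rm r}<t_{\rm KS}$.*

**Proof.** Lemmas 1 and 4 give $\|\mathcal L^nh\|_4\le C$ for all $n$. Let $u_{j+1}=T_{t-\delta}(Q_*+u_j)-Q_*$. Apply (8) at time $j$ with $g=\mathcal L^{n-1-j}h$, and sum over $j$:
$$u_n[h]=u_0[\mathcal L^nh]+O\Big(\sum_{j<n}(\|u_j\|^2+\delta)\Big).\tag{10}$$

First take $\delta=0$ and $u_0=sv$. Then $0\preceq u_n\preceq Q_n-Q_*$, so $u_n[h]=\|u_n\|$. By induction, (10) gives $\|u_n\|\le Cs$ for $n\le c/s$. Also $v[\mathcal L^nh]\ge ca_n\ge c$, by (4), Lemma 1 and (6). Hence $\|u_n\|\ge cs-Cns^2$. Choosing $s$ to be a small multiple of $1/n$ proves the first assertion.

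Next take $\delta>0$ and $u_0=0$. Now $u_n\preceq0$, so $u_n[h]=-\|u_n\|$. By induction, (10) gives $\|u_n\|\le Cn\delta$ for $n\le c/\sqrt\delta$. Since $Q_n(t-\delta)\succeq Q_*+u_n$, the second assertion follows from (3). ∎

## V. VARIATIONAL PRINCIPLE

For a symmetric kernel, and with $\varphi(x)=x\log x$, the complexity of [6] reads
$$\Sigma(Q)=\frac{k+1}2\,\mathbb E\,\varphi\big(\overline{w_1\,\pi w_2}\big)-\mathbb E\,\varphi\Big(\overline{\pi w_1\cdots\pi w_{k+1}}\Big),$$
where the $w_i\sim Q$ are independent. It is continuous on $\mathcal P$.

We use Lemma 1 of [6], in the form proved in Appendix A of that paper. If $\pi$ is frustrated, $Q\in\mathcal P$ and $TQ\ne Q$, then
$$\frac{d}{ds}\Sigma\big((1-s)Q+sTQ\big)\Big|_{s=0}<0.\tag{11}$$
The bound in [6] applies (11) to a global minimum. Local minima turn out to give the exact threshold. Similar links between stability and local minima are known for belief propagation on finite graphs [14] and for density evolution in coding [15].

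**Proposition 4.** *Let $\pi$ be positive and frustrated, with $\rho<1$. Then $Q_*$ is a strict local minimum of $\Sigma$ in the weak topology. Reconstruction is solvable if and only if $\Sigma$ has a local minimum other than $\delta_{\mathbf 1}$. Along the family $\pi_t$,*
$$t_{\rm r}=\inf\{t:\ \Sigma_t\text{ has a local minimum other than }\delta_{\mathbf 1}\}.\tag{12}$$

**Proof.** By (11), every local minimum is a fixed point. A non-trivial one therefore implies solvability, whatever the value of $\rho$.

Consider the flow $\dot R_s=TR_s-R_s$. Its right side is a polynomial on the Banach space of signed measures. The integral form
$$R_s=e^{-s}R_0+\int_0^se^{-(s-s')}\,TR_{s'}\,ds'$$
shows that the solution stays in $\mathcal P$ for all times.

Put $u_s=R_s-Q_*$, and let $L_s$ have type $(R_s,Q_*)$. Iterating the integral equation gives
$$u_s=e^{-s}\sum_{n\ge0}\ \int_{0<s_1<\dots<s_n<s}L_{s_n}\cdots L_{s_1}u_0\ ds_1\cdots ds_n.$$
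While the flow remains in $\mathcal U$, Lemma 2 implies
$$\|u_s\|\le Ce^{-(1-\rho-\gamma)s}\|u_0\|.$$
Choose $\gamma<1-\rho$. If $R_0$ is close to $Q_*$, the flow never leaves $\mathcal U$ and converges to $Q_*$.

If also $R_0\ne Q_*$, then $R_0$ is not a fixed point. By (11), $\Sigma(R_s)$ is non-increasing, with negative derivative at $s=0$. Hence $\Sigma(R_0)>\Sigma(Q_*)$.

The kernels $\pi_t$ are all frustrated, and $\rho(t)<1$ for almost every $t$ by Proposition 2. This gives (12). ∎

## VI. EXPONENTS FOR THE POTTS CHANNEL

**Proposition 5.** *There is a $q_0$ such that, for $q\ge q_0$ and $k\ge k_0(q)$, both the ferromagnetic and the antiferromagnetic Potts channels satisfy*
$$I_\infty(t_{\rm r}+\delta)-I_*\asymp\delta^{1/2},\qquad I_\ell(t_{\rm r})-I_*\asymp\ell^{-1},\qquad\ell_\theta(\delta)\asymp\delta^{-1/2}$$
*as $\delta\downarrow0$ and $\ell\to\infty$, for every sufficiently small fixed $\theta>0$.*

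In view of (2), we need only the upper bounds. They follow once the quadratic term in (9) is shown to be negative. We evaluate that term in the Gaussian limit used by Sly [4].

### A. Large degree

In this subsection, constants depend only on $q$. All laws are invariant under permutations of the colors. For such a law, or a difference of two, put $\sigma(u)=2u[h]/(q-1)$. The second moment of $w-\mathbf 1$ under $u$ is then $\sigma(u)\Pi$, where $\Pi$ projects onto mean-zero vectors.

Let $Z_1,\dots,Z_q$ be independent standard Gaussians, and define
$$W_s(x)=e^{\sqrt sZ_x-s/2},\qquad\Gamma_s[g]=\mathbb E\,g(W_s),\qquad G(s)=\sigma(\Gamma_s).$$
Itô's formula gives
$$\frac d{ds}\Gamma_s[g]=\Gamma_s[\mathcal Dg],\qquad\mathcal Dg(w)=\tfrac12\sum_xw(x)^2\,\partial_x^2g(w).$$
The function $G$ increases from $0$ to $q$, and $G'(0)=1$. Appendix B proves these facts and the following lemma.

**Lemma 5.** *For $q$ large, $\sup_{s>0}G(s)/s>1$, and $G''(s)<0$ at every maximizer.*

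Let $k\to\infty$ with $k\lambda^2$ bounded and $k\lambda^2\sigma(Q)\to s$. Let $M$ be a product of $k-O(1)$ independent factors $\pi w_i=\mathbf 1+\lambda(w_i-\mathbf 1)$, with $w_i\sim Q$. By the central limit theorem, $\log M$ converges to a Gaussian with covariance $s\Pi$ and mean $-\frac s2(1-\frac1q)\mathbf 1$. The exponential of this limit, multiplied by an independent scalar of mean one, is distributed as $W_s$. Since $\mathbb E|M|^2$ is bounded,
$$\mathbb E\,g(M)\to\Gamma_s[g]\qquad\text{for continuous homogeneous }g.\tag{13}$$

Suppose $\tau G(s_1)>s_1$ for some $s_1>0$, and take $k\lambda^2=\tau$. By (13), for large $k$ the condition $\tau\sigma(Q)\ge s_1$ is preserved by $T$. It holds for $P$, because $\sigma(P)=q$. So the problem is solvable.

Now work at the threshold, along any subsequence on which $k\lambda^2\to\tau$ and $k\lambda^2\sigma(Q_*)\to s$. The preceding paragraph and (13) give
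$$\tau\le\Big(\sup_{s'>0}G(s')/s'\Big)^{-1}<1,\qquad s=\tau G(s).\tag{14}$$
Thus $t_{\rm r}<t_{\rm KS}$, and $Q_*$ is non-trivial. By symmetry $V=\mathbb R^q$, and the function $f$ of Lemma 3 is symmetric.

For a non-negative vector $m$ and $j\ge2$, the $j$th derivative of $w\mapsto g(m\,\pi w)$ is $O(|\lambda|^j\,\bar m\,\|g\|_j)$. Since $\mathcal Lf-f$ is linear and $k\lambda^2\le1$, we obtain
$$\sup_\Delta|D^jf|\le C|\lambda|\,\|f\|_5\qquad(3\le j\le5).$$
The Hessian of $f$ at $\mathbf 1$ is scalar by symmetry. We can therefore normalize $f$ so that $\|f-h\|_5=O(|\lambda|)$.

Taylor expansion gives, for symmetric differences $u$,
$$u[w\mapsto f(m\,\pi w)]=\lambda^2\sigma(u)\,\mathcal Df(m)+O(|\lambda|^3\,\bar m\,\|u\|),$$
$$(u\otimes u)[f(m\,\pi w_1\,\pi w_2)]=\lambda^4\sigma(u)^2\,\mathcal D^2f(m)+O(|\lambda|^5\,\bar m\,\|u\|^2).$$

Insert the first formula into $u[f]=u[\mathcal Lf]$, with $u=P-\delta_{\mathbf 1}$. By (13), the limit is $\tau G'(s)=1$. As $\tau<1$, this excludes $s=0$. Then (14) shows that $s$ maximizes $G(s)/s$.

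The second formula gives, uniformly in $u$,
$$\binom k2T(u,u,Q_*,\dots,Q_*)[f]=\frac{\tau^2G''(s)}{q-1}\,u[h]^2+o(1)\|u\|^2.\tag{15}$$
The maximizers form a compact subset of $(0,\infty)$. By Lemma 5, the coefficient in (15) is therefore negative and bounded away from zero.

### B. Proof of Proposition 5

Fix a large $k$, and let constants depend on it again. Put $d(u)=\|u\|-|u[h]|$, which vanishes if $u\succeq0$. We have $u[h]^2\ge\|u\|^2/2-d(u)^2$. So (9) and (15) give, for small $|\delta|$ and $\|u\|\le\varepsilon_0$,
$$(T_{t_{\rm r}+\delta}Q-Q_*)[f]\le u[f]+\delta\,(b+o(1))-c\|u\|^2+C\,d(u)^2.\tag{16}$$
We take $\varepsilon_0$ small enough that $|o(1)|\le b/2$. Since $f$ is close to $h$, we have $|u[f]|\le2\|u\|$ always, and $u[f]\asymp\|u\|$ for $u\succeq0$.

*Above the threshold.* As $\delta\downarrow0$, $Q_*(t_{\rm r}+\delta)$ decreases to a fixed point dominating $Q_*$, hence to $Q_*$ itself. For $Q=Q_*(t_{\rm r}+\delta)$, (16) gives $\|u\|^2\le C\delta$. By (3), this is the first upper bound.

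*At the threshold.* Let $p_n=Q_n(t_{\rm r})-Q_*\succeq0$. For large $n$, (16) gives $p_{n+1}[f]\le p_n[f]-c\,p_n[f]^2$. Hence $\|p_n\|\le C/n$, which is the second upper bound.

*Below the threshold.* Write
$$u_n=Q_n(t_{\rm r}-\delta)-Q_*=p_n-m_n,\qquad m_n\succeq0.$$
Then $\|u_n\|\le p_n[h]+m_n[h]=2\|p_n\|-u_n[h]$, so $d(u_n)\le C/n$. Take a large constant $K$. For $n\ge K/\sqrt\delta$ with $\|u_n\|\le\varepsilon_0$, the numbers $y_n=u_n[f]$ satisfy
$$y_{n+1}\le y_n-b\delta/4-cy_n^2.$$
Such a sequence spends $O(\delta^{-1/2})$ steps in $|y|\le\sqrt\delta$. It spends $O(1+2^{-j}\delta^{-1/2})$ steps in $2^j\sqrt\delta<|y|\le2^{j+1}\sqrt\delta$. Summing over $j$, we find some $n\in[K/\sqrt\delta,\,C/\sqrt\delta]$ with $\|u_n\|>\varepsilon_0$.

At this time $\|p_n\|\le C\sqrt\delta$, so $\|m_n\|\ge\varepsilon_0/2$. By (3), for small $\delta$,
$$I_n(t_{\rm r}-\delta)-I_*=p_n[e]-m_n[e]\le-c\,\varepsilon_0.$$
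This is the third upper bound. ∎

## VII. CONCLUSION AND OPEN PROBLEMS

The reconstruction threshold satisfies the stability criterion for a dynamical glass transition, as well as the existence criterion of [6]. The KS threshold and the discontinuous thresholds solve the same equation, $\rho=1$. Neither (1) nor (12) is a closed formula: the first involves $Q_*$, and the second a local minimization over $\mathcal P$.

Two questions remain open here. The first is whether the bounds (2) are sharp for every Potts channel with $q\ge5$. We have proved this only for large $q$ and $k$, without explicit values of $q_0$ and $k_0$. For large $k$, the proof applies to any $q$ for which the conclusion of Lemma 5 holds.

The second concerns hard constraints, such as proper colorings. Our estimates need the entries of a product of steps to be comparable, and they do not cover kernels with zero entries.

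## APPENDIX A: ESTIMATES ON MATRIX PRODUCTS

**Proof of Lemma 1.** Both sides of each inequality are homogeneous of degree one in $B$, so let $|B|=1$. The linear form $\nu(w)=\overline{Bw}$ then lies between two positive constants on $\Delta$. Put
$$\psi(w)=Bw/\nu(w),\qquad N(w,\xi)=\nu(w)B\xi-\nu(\xi)Bw.$$
Homogeneity of $g$ gives
$$D^2(g\circ B)(w)(\xi,\xi)=\nu(w)^{-3}\,D^2g(\psi(w))\big(N(w,\xi),N(w,\xi)\big).$$
The vector $N$ is a fixed linear function of $Bw\wedge B\xi$. Its coefficients are therefore $O(\|\wedge^2B\|)$. The derivatives of $\psi$ and $1/\nu$ are bounded, so further differentiation proves (i).

For (ii), define the matrix $Z$ by $Zw=Bw-\nu(w)\psi(\mathbf 1)$. The function $h(y)-|y-\psi(\mathbf 1)|^2/2$ is affine on $\Delta$. Hence $h(Bw)$ and $|Zw|^2/(2\nu(w))$ differ by a linear function of $w$. As $Z\mathbf 1=0$ and the support of $Q$ spans,
$$(Q-\delta_{\mathbf 1})[h\circ B]=Q\big[|Zw|^2/(2\nu(w))\big]\ge c_Q\|Z\|^2.$$
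Finally, $B-Z$ has rank one and both matrices are bounded. So $\|\wedge^2B\|\le C\|Z\|$. ∎

**Proof of Lemma 2.** Let $C_0$ be the constant in the submultiplicativity of $\kappa$. Choose $N$ with $C_0a_N<(\rho+\gamma)^N$. The expectation of $\kappa$ over $N$ steps is continuous in their kernels and types, so this inequality persists in a neighborhood. Cutting a product into blocks of length $N$ gives the upper bound.

For the lower bound, assume $\rho>\gamma$. Associate with $B$ the linear map
$$\mathcal A(B):\ Y\mapsto(\wedge^2B)\,Y\,(\wedge^2B)^\top/|B|^3$$
on symmetric matrices. Let $B_1,\dots,B_m$ be independent blocks of $N$ steps, and put $\mathcal A_j=k^N\mathbb E\mathcal A(B_j)$. Since $|BB'|\asymp|B||B'|$,
$$C_1^{-m}\le\frac{k^{mN}\,\mathbb E\,\kappa(B_m\cdots B_1)}{\operatorname{tr}(\mathcal A_m\cdots\mathcal A_1\,\mathrm{Id})}\le C_1^m,$$
with $C_1$ independent of $N$. The maps preserve positive semidefinite matrices. So the denominator is comparable to $\|\mathcal A_m\cdots\mathcal A_1\|$.

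For unperturbed steps, all $\mathcal A_j$ equal one map $\mathcal A_*$. Its spectral radius $R$ must then be at least $\rho^N/C_1$.

Split the space as $E\oplus F$, where $E$ belongs to the eigenvalues of modulus $R$ and $F$ to the others. In adapted norms, and for small $\epsilon>0$, the map $\mathcal A_*$ expands $E$ by at least $R-\epsilon$ and $F$ by at most $R-4\epsilon$. Every sufficiently close map preserves the cone $\{|Y_F|\le|Y_E|\}$, and on this cone it multiplies $|Y_E|$ by at least $R/2$. In a small neighborhood we therefore have
$$k^{mN}\,\mathbb E\,\kappa(B_m\cdots B_1)\ge c\,\big(\rho^N/(2C_1^2)\big)^m.$$
Choose $N$ with $\rho^N/(2C_1^2)\ge(\rho-\gamma)^N$. For other lengths, append fewer than $N$ steps and use submultiplicativity. ∎

## APPENDIX B: THE GAUSSIAN CHANNEL

We prove Lemma 5. The law $\Gamma_s$ describes the posterior $\eta$ of a uniform color $X$ given the observation $\sqrt s\,e_X+Z$. Put
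$$r=\mathbb E\,\eta(X)=\mathbb E\sum_x\eta(x)^2,\qquad\text{so that}\qquad G=\frac{q^2r-q}{q-1}.$$
Applying $\mathcal D$ to $\sum_x\eta(x)^2$ gives
$$\partial_sr=\mathbb E\operatorname{tr}\big[(\mathrm{diag}\,\eta-\eta\eta^\top)^2\big].$$
This shows that $G$ is increasing and that $G'(0)=1$. Since $(\sum\eta^2)^2\le\sum\eta^3$, it also gives $\partial_sr\le r$.

Use the variable $\beta=\sqrt s$, and let $\beta_c=\sqrt{2\log q}$. Let $\Phi$ be the Gaussian distribution function, and let $\Lambda$ be an independent standard logistic variable. Condition on $X=1$. Then $\eta(1)$ is the logistic function of $\beta(\beta+Z_1-F)$, where
$$F=\beta^{-1}\log\sum_{j\ge2}e^{\beta Z_j}.$$
Integrating over $Z_1$ yields
$$r=\mathbb E\,\Phi(H),\qquad H=\beta-F-\Lambda/\beta.$$

We have $\partial_\beta F=-S/\beta^2$, where $S\in[0,\log q]$ is the entropy of the weights proportional to $e^{\beta Z_j}$. This entropy decreases with $\beta$. So $F$ is decreasing and convex in $\beta$. Markov's inequality at $\beta_c$ gives
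$$\mathbb P(F>\beta_c+x)\le e^{-\beta_cx}\qquad(\beta\ge\beta_c,\ x>0).\tag{17}$$
Also $F\ge\max_{j\ge2}Z_j=\beta_c+o(1)$ in probability as $q\to\infty$.

*Location of the maximizers.* At $\beta=\beta_c+y$ with $y>0$ fixed, the last two facts give $r\to\Phi(y)$. Since $y$ is arbitrary,
$$\sup_s\,(r-1/q)/s\ge(1-o(1))\,\beta_c^{-2}.\tag{18}$$
In particular, $\sup G(s)/s>1$ for large $q$.

On $0.95\beta_c\le\beta\le\beta_c+1$, the ratio in (18) is at most $(\Phi(1)+o(1))/(0.95\beta_c)^2$. This is too small, because $\Phi(1)<0.85<0.95^2$.

On $\beta\le0.95\beta_c$, the inequality $\partial_sr\le r$ bounds the ratio by the value of $r$ at $0.95\beta_c$. That value is at most
$$\mathbb P\big(\max_{j\ge2}Z_j<0.97\beta_c\big)+\mathbb P\big(\Lambda<-0.009\beta_c^2\big)+\Phi(-0.01\beta_c)=o(\beta_c^{-2}).$$

Together with $r\le1$, these bounds show that every maximizer has $\beta_c+1\le\beta\le2\beta_c$. By (18), $r=1-o(1)$ there. Stationarity of the ratio then gives
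$$\partial_\beta r=2(r-1/q)/\beta\ge1/\beta.$$

*Curvature.* In this range, with primes denoting $\beta$-derivatives,
$$|H'|\le2+|\Lambda|,\qquad H''\le2|\Lambda|/\beta^3.$$
The second bound uses the convexity of $F$. By (17),
$$\mathbb P(H<0)\le\mathbb P(F>\beta_c+\tfrac12)+\mathbb P(\Lambda>\beta/2)\le2e^{-\beta_c/2}.$$
The term $-HH'^2$ below is non-positive unless $H<0$. Cauchy–Schwarz therefore gives
$$\partial_\beta^2r=\mathbb E\,\Phi'(H)\,(H''-HH'^2)\le C\beta^{-3}+Ce^{-\beta_c/4}=o(\beta^{-2}),$$
with $C$ absolute. Finally,
$$4\beta^2\,\partial_s^2r=\partial_\beta^2r-\beta^{-1}\partial_\beta r\le-(1-o(1))\beta^{-2}<0$$
for large $q$. ∎
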